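\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Mc}{\mathcal{M}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\covol}{covol}

\begin{document}
\title[Counting CMC tori]{Counting Spectral Data for Constant Mean Curvature Tori in $S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Carberry and Schmidt proved that the spectral curves of constant mean curvature (CMC) tori in $S^3$ are dense among the smooth spectral curves of the sinh-Gordon equation. We determine their number and distribution. For every mean curvature and every genus $g\ge1$, the number of families of tori with smooth spectral curve of genus $g$ and area at most $T$ is asymptotic to $c\,T^{g+2}$, where $0<c<\infty$. The spectral curves equidistribute with respect to a finite measure of full support. Independently of them, the conformal types equidistribute in the modular surface. No bound on the curvature or on the conformal type is assumed.
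\end{abstract}

\section{Introduction}
Constant mean curvature (CMC) tori in $S^3$ are classified by algebraic data \cite{PS,Hi,Bo}. These are a real hyperelliptic curve called the spectral curve, two Sym points which fix the mean curvature, and a line bundle. For a curve of genus $g$ the line bundle moves freely in a real $g$-dimensional torus, but the curve must satisfy transcendental periodicity conditions. To understand how many CMC tori there are, one must locate the solutions of these conditions in the space $\Hc^g$ of all smooth spectral curves.

Solutions of arbitrarily large genus were first found near singular curves, for CMC tori in $\R^3$ in \cite{EKT,Ja} and for minimal tori in $S^3$ in \cite{Ca}. The tori in $S^3$ of spectral genus at most one were studied in detail in \cite{KSS}. Carberry and Schmidt \cite{CS} then proved a global result: for every pair of Sym points, the spectral curves of CMC tori in $S^3$ are dense in $\Hc^g$. Later work has treated the corresponding closure for $\R^3$ \cite{CS2,CKKS} and the structure of the isoperiodic sets \cite{HOS,Og}. As far as we know, no asymptotic count of these tori has been given.

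We strengthen the density theorem to a count, which is Theorem~\ref{thm:main}. Fix $g\geq1$ and the Sym points, and let $N(T)$ be the number of families of tori of area at most $T$ with spectral curve in $\Hc^g$. We show that
\[
N(T)\sim m(\Hc^g)\,T^{g+2}\qquad(T\to\infty),
\]
where $m$ is a finite measure on $\Hc^g$ whose density is given by a formula and is positive almost everywhere. The spectral curves are distributed according to $m$. The conformal types are distributed according to hyperbolic area on the modular surface, independently of the curves. The theorem includes minimal tori, whose Sym points are antipodal.

The periods of a torus form a primitive integer matrix of size $(g+2)\times 2$. The period map is generically a local diffeomorphism by \cite{CS}. So on compact sets the count is a lattice point problem, of the kind solved for rational subspaces by W.~M.~Schmidt \cite{Sch} and refined in \cite{HK}. There is a similar link between square-tiled surfaces and volumes of strata \cite{EO}. Our main task is to prove that no mass escapes. The area does not bound the periods, and the spectral curve and the conformal type can degenerate together.

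We use the fact that the area density is a Bergman kernel. It follows that branch points which are distant, on the scale set by the area density, come in exponentially close pairs (Lemma~\ref{lem:scale}). Each cluster of such pairs has one short and one long period vector, and these are nearly orthogonal (Lemma~\ref{lem:periods}). The other branch points already constrain the conformal type, so this orthogonality is a real restriction on the integers, and o-minimality turns it into a saving in the count. Very long and thin tori need two further arguments, a dimension bound for limits of isoperiodic sets (Lemma~\ref{lem:null}) and the argument principle (Lemma~\ref{lem:thin}).

In section 2 we recall the spectral description of CMC tori and compute their area. In section 3 we state and prove Theorem~\ref{thm:main}. We obtain no error term and no uniformity in $g$, we do not evaluate the integral $m(\Hc^g)$, and we do not count tori with singular spectral curves.

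\section{Spectral Curve Approach}
A CMC surface in $S^3$ without umbilics is described by a solution $u$ of $u_{t\bar t}+2\sinh 2u=0$ and by Sym points $\lambda_1$ and $\lambda_2=e^{2i\theta}\lambda_1$ on $S^1$, with $0<\theta<\pi$. The equation is the integrability condition for $dF_\lambda=\Omega_\lambda F_\lambda$, where
\[
\Omega_\lambda=\begin{pmatrix}-u_t/2&\lambda^{-1}e^u\\ e^{-u}&u_t/2\end{pmatrix}dt-\begin{pmatrix}-u_{\bar t}/2&e^{-u}\\ \lambda e^{u}&u_{\bar t}/2\end{pmatrix}d\bar t .
\]
The immersion is $F_{\lambda_1}^{-1}F_{\lambda_2}$. It has mean curvature $\pm\cot\theta$ and induced metric $|\lambda_1-\lambda_2|^2e^{2u}|dt|^2$. We fix the Sym points throughout.

As in \cite{CS}, let $\Hc^g$ be the set of polynomials $a$ of degree $2g$ with simple roots and leading coefficient of modulus one, for which $\lambda^{-g}a(\lambda)>0$ on $S^1$. It is a connected manifold. The roots $\eta_1,\dots,\eta_g$ in the punctured unit disc are local coordinates, and they define a Lebesgue measure $da$. The spectral curve is $y^2=\lambda a(\lambda)$, with hyperelliptic involution $\sigma$. \emph{Odd} will always refer to $\sigma$.

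We work on the half $X^+$ of the curve which lies over $|\lambda|\le1$, and use the coordinate $w=1/\lambda$. So $X^+$ is a double cover of the complement of the \emph{hole} $\{|w|<1\}$. It is ramified at the point $x_0$ over $w=\infty$ and over the \emph{branch points} $1/\eta_j$. The points over the branch points and over the Sym points are called \emph{vertices}.

For $\omega\in\C$ let $p_\omega$ be the harmonic function on $X^+\setminus\{x_0\}$ which vanishes on $\partial X^+$ and equals $\Re(\omega\sqrt w)+o(1)$ at $x_0$. It is odd. Put $\Theta_\omega=2\partial p_\omega$. By reflection, the $\Theta_\omega$ extend to the differentials $b(\lambda)\,d\lambda/(\lambda y)$ with imaginary periods used in \cite{CS}. Let $q_\omega$ be the multivalued primitive of $\Theta_\omega$ which is odd near $x_0$. There
\begin{equation}\label{eq:K}
q_\omega=\omega w^{1/2}+\bigl(K'\omega-K\bar\omega\bigr)w^{-1/2}+O(w^{-3/2}),
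\end{equation}
and this defines $K=K(a)$.

Let $\Lambda_a$ be the group of $\omega$ for which $e^{q_\omega}$ is single-valued and takes one and the same value $\pm1$ over both Sym points. By \cite{PS,Hi,Bo}, each $a$ gives a $g$-dimensional family of CMC immersions of the plane. Their periods are the elements $\omega\in\Lambda_a$, and $e^{\pm q_\omega}$ are the eigenvalues of the monodromy along $\omega$. Thus the set $\Hc^g(\lambda_1,\lambda_2)$ of spectral curves of tori consists of those $a$ for which $\Lambda_a$ is a lattice. For such $a$ we write $\Area(a)$ for the area of the immersed torus $\C/\Lambda_a$. Its conformal type $\tau(a)$ is a point of the modular surface $\Mc$.

Put $n=g+2$. Continue $q_\omega$ along disjoint arcs to the vertices $v_1,\dots,v_g$ over the branch points and to vertices $s_1,s_2$ over the Sym points, and set
\[
\varphi_a(\omega)=\frac1{\pi i}\Bigl(q_\omega(v_1),\dots,q_\omega(v_g),\frac{q_\omega(s_1)+q_\omega(s_2)}2,\frac{q_\omega(s_1)-q_\omega(s_2)}2\Bigr)\in\R^n .
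\]
Then $\Lambda_a=\varphi_a^{-1}(\Z^n)$, and other arcs change $\varphi_a$ by an element of $GL(n,\Z)$.

\begin{lemma}\label{lem:zeros}
Let $\omega\ne0$. Suppose that, over a disc which contains $j$ branch points, $\Theta_\omega$ has an odd primitive $q$ vanishing at all vertices. Let $\nu$ be the winding number of $q^2$ along the boundary of the disc. Then $\nu\ge j$ if the disc misses the hole, and $\nu\ge j+2$ if it contains the hole. In particular $\varphi_a$ is injective.
\end{lemma}
\begin{proof}
The function $q^2$ is holomorphic in $w$ and vanishes at the branch points. This gives the first case. In the second case $q^2$ is real on the boundary of the hole, so it extends by reflection to an annulus, where it has $2\nu$ zeros. It vanishes at the branch points, at their mirror images, and doubly at both Sym points. Finally, if $\varphi_a(\omega)=0$ with $\omega\neq0$, then a large disc has $\nu=1$, which is impossible.
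\end{proof}

Part (a) of the next lemma is the classical reproducing property of the Bergman kernel. Part (b) is a form of Hitchin's energy formula \cite[Theorem 13.17]{Hi}. We write $\|\Xi\|^2=\frac i2\int_{X^+}\Xi\wedge\bar\Xi$.

\begin{lemma}\label{lem:area}
\textup{(a)} $K$ is real, and $K\ge\pi|c|^2/\|\Xi\|^2$ for every nonzero holomorphic form $\Xi$ on $X^+$ which equals $c\,d(w^{-1/2})$ at $x_0$.

\textup{(b)} For $a\in\Hc^g(\lambda_1,\lambda_2)$ we have $K(a)\ge1$ and
\[
\Area(a)=|\lambda_1-\lambda_2|^2K(a)\covol(\Lambda_a).
\]
\end{lemma}
\begin{proof}
(a) Write $p_\omega=\Re(\omega P)$ and $\Theta_\omega=\omega\Theta'+\bar\omega\Theta''$. Then $dP=\Theta'+\overline{\Theta''}$, and $\Theta''$ is holomorphic with value $-K\,d(w^{-1/2})$ at $x_0$. Since $P=0$ on $\partial X^+$, Stokes' theorem gives $\frac i2\int\Xi\wedge\overline{\Theta''}=-\pi c$. Taking $\Xi=\Theta''$ gives $\|\Theta''\|^2=\pi K$. Now apply the Cauchy--Schwarz inequality.

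(b) Let $(\phi_1,\phi_2)$ be a Floquet solution near $x_0$. The $dt$-part of $\Omega_\lambda$ gives $\phi_2/\phi_1=e^{-u}w^{-1/2}+O(w^{-1})$. Hence the coefficient of $w^{-1/2}$ in $d\log\phi_1$ is a closed periodic form with $d\bar t$-part $-e^{-2u}d\bar t$. Integrating along $\omega\in\Lambda_a$ and comparing with \eqref{eq:K}, we see that $K$ is the mean of $e^{-2u}$. By the sinh-Gordon equation this is also the mean of $e^{2u}$, and hence of $\cosh 2u$.
\end{proof}

\section{Counting spectral curves of constant mean curvature tori in $S^3$}
Let $g\ge1$. On triples $(a,\omega_1,\omega_2)$ consider the locally defined real-analytic map
\[
\Pi(a,\omega_1,\omega_2)=\bigl(\varphi_a(\omega_1),\varphi_a(\omega_2)\bigr)\in\R^{2n}.
\]
Source and target have the same dimension. Let $J(a)$ be the absolute value of its Jacobian determinant at $(a,1,i)$. Carberry and Schmidt proved that the map $a\mapsto\varphi_a(\C)$ to the Grassmannian has invertible differential on an open dense set \cite[(I) and (II) in the proof of Theorem 3.1]{CS}. Hence $J>0$ outside a proper analytic subset. We define a measure on $\Hc^g$ by
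\[
dm=\frac{\zeta(2)}{n\,\zeta(n)\zeta(n-1)}\,\frac{J(a)\,da}{\bigl(|\lambda_1-\lambda_2|^2K(a)\bigr)^{n}},
\]
and we let $m_{\Mc}$ be the hyperbolic probability measure on $\Mc$. Put
\[
\Hc_T=\{a\in\Hc^g(\lambda_1,\lambda_2)\mid\Area(a)\le T\}.
\]

\begin{theorem}\label{thm:main}
For each $g\ge1$ and each $\lambda_1\ne\lambda_2\in S^1$, the measure $m$ is finite and has full support. The number $N(T)$ of connected components of $\Hc_T$ is finite, and
\[
N(T)\sim m(\Hc^g)\,T^{g+2}\qquad(T\to\infty).
\]
All but $o(T^{g+2})$ of the components are single points. If $a_1,\dots,a_{N(T)}$ are chosen one from each component, then for every bounded continuous function $f$ on $\Hc^g\times\Mc$,
\[
\lim_{T\to\infty}\frac1{T^{g+2}}\sum_{j=1}^{N(T)}f\bigl(a_j,\tau(a_j)\bigr)=\int f\,dm\,dm_{\Mc}.
\]
\end{theorem}
\begin{proof}
In Definition~\ref{def:G} we introduce sets $\Gc(Y)$ which increase to $\Hc^g\times\Mc$ as $Y\to\infty$. We identify $a\in\Hc_T$ with $(a,\tau(a))$, and prove two statements.
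\begin{enumerate}
\item[(I)] $\Gc(Y)$ has finite measure. Finitely many components of $\Hc_T$ meet $\Gc(Y)$, and all but $o(T^n)$ of these are points. The limit formula holds when the sum and the integral are restricted to $\Gc(Y)$. This is Lemma~\ref{lem:bulk}.
\item[(II)] The number $N_Y(T)$ of components of $\Hc_T$ not contained in $\Gc(Y)$ is finite for large $Y$, and $\limsup_{T\to\infty}T^{-n}N_Y(T)\to0$ as $Y\to\infty$. This follows from Lemmata~\ref{lem:thick}, \ref{lem:middle} and \ref{lem:thin}.
\end{enumerate}
By (I), for $Y'>Y$ the measure of $\Gc(Y')\setminus\Gc(Y)$ is at most $\limsup T^{-n}N_Y(T)$. So $m$ is finite by (II). The remaining assertions follow by letting first $T$ and then $Y$ tend to infinity.
\end{proof}

The constants in $O(\cdot)$, $\lesssim$ and $\asymp$ depend only on $g$ and the Sym points unless we say otherwise. \emph{Definable} refers to the o-minimal structure $\R_{\rm an,exp}$ \cite{DM}. We use cell decomposition, Hardt's triviality theorem, and the uniform bound on the number of components in a definable family \cite{vdD}. We also use two further facts. A bounded definable set of dimension $d$ can be covered by $O(\delta^{-d})$ balls of radius $\delta\le1$, with a constant depending on the set \cite[Chapter 5]{YC}. Integrals of semialgebraic functions over semialgebraic families are definable functions of the parameters \cite{CLR}.

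By a \emph{chain} we mean an integral $1$-chain in $X^+\setminus\{x_0\}$ whose boundary consists of vertices. It has a class in the odd part $V$ of $H_1(X^+\setminus\{x_0\},\text{vertices};\Q)$, a space of dimension $n$. Its \emph{period vector} $U(\gamma)\in\C$ is defined by
\[
\int_\gamma\Theta_\omega=i\Im\bigl(\omega U(\gamma)\bigr)\qquad(\omega\in\C).
\]
A chain is \emph{simple} if it consists of at most $N_0$ lifts of segments and circular arcs. The number $N_0=N_0(g)$ is chosen large enough for the constructions below.

For each genus up to $g$, partition the space of spectral curves into finitely many semialgebraic \emph{cells}, over each of which $V$ is trivialised and the arcs defining $\varphi_a$ are fixed. Apply Hardt's theorem to the semialgebraic family of curves equipped with a simple chain. It shows that over each cell the simple chains represent only finitely many classes. The differentials $\Theta_\omega$ are determined by linear equations whose coefficients are abelian integrals. So $K$, $U$ and $\varphi_a$ are definable on each cell.

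By Lemma~\ref{lem:area}, the $a\in\Hc_T$ which lie in a given cell and have a given plane $\varphi_a(\C)$ form a member of a fixed definable family. Hence:
\begin{equation}\label{eq:plane}
\text{each cell and each plane account for $O(1)$ components of $\Hc_T$.}
\end{equation}

\begin{definition}\label{def:G}
Represent points of $\Mc$ in the standard fundamental domain. Let $\Gc(Y)$ be the set of $(a,\tau)$ such that $\Im\tau\le Y$ and $|\varphi_a(\omega)|^2\le YK(a)|\omega|^2$ for all $\omega$.
\end{definition}

\begin{lemma}\label{lem:bulk}
Statement \textup{(I)} holds.
\end{lemma}
\begin{proof}
Put $D=\Im(\bar\omega_1\omega_2)$. Over a cell, let $\mathcal F$ be the set of $(a,\omega_1,\omega_2)$ with $0\le\arg\omega_1<\pi$, with $\tau=\omega_2/\omega_1$ in the fundamental domain, with $(a,\tau)\in\Gc(Y)$, and with $|\lambda_1-\lambda_2|^2K(a)D\le1$. It is definable. Since $|\omega_j|^2\lesssim YD$, the set $\Pi(\mathcal F)$ is bounded. A pair $(\omega_1,\omega_2)$ is a basis of $\Lambda_a$ exactly when the matrix $\Pi(a,\omega_1,\omega_2)$ is integral and primitive, meaning that its rows generate $\Z^2$. So we must count primitive matrices in $\sqrt T\,\Pi(\mathcal F)$.

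Split $\mathcal F$ into finitely many open definable sets on which $J>0$ and $\Pi$ is injective, and a remainder of dimension less than $2n$. The remainder contributes $O_Y(T^{n-1/2})$ integer matrices, and so by \eqref{eq:plane} it contributes $O_Y(T^{n-1/2})$ components. Every other matrix gives an isolated point of $\Hc_T$. Indeed, nearby tori of area at most $T$ have only finitely many planes, and $a\mapsto\varphi_a(\C)$ is locally injective.

Primitive matrices have density $1/(\zeta(n)\zeta(n-1))$ in the dilates of any bounded Jordan measurable set, as in \cite{Sch}. To see this, sieve by finitely many primes. In a box of side $\sqrt T$, there are $O(T^n/j^n)$ matrices of rank two whose rows lie in a given sublattice of index $j$. The sum of $j^{-n}$ over all sublattices converges because $n\geq3$, so the other primes are negligible, as are the matrices of lower rank.

Bounded definable sets are Jordan measurable. So the limit in (I) is this density times the integral of $f$ over $\mathcal F$ against the pull-back of Lebesgue measure, which has finite mass. As $\Pi$ is $GL(2,\R)$-equivariant, the pull-back is
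\[
J(a)D^{n-2}\,da\,d^2\omega_1\,d^2\omega_2=\tfrac12J(a)D^{n-1}\,da\,dD\,d(\arg\omega_1)\,\frac{d^2\tau}{(\Im\tau)^2}.
\]
The fundamental domain has area $\pi/3$. Integrating over $D$ and $\arg\omega_1$ therefore gives $m\otimes m_{\Mc}$.
\end{proof}

We turn to (II). We first need period estimates which are uniform over all degenerations. Let $D(c,r)$ denote a disc in the $w$-plane.

\begin{lemma}\label{lem:flux}
Let $p$ be an odd harmonic function on the part of $X^+$ over $\overline{D(c,2r)}$ which vanishes on $\partial X^+$. Regard $|p|$ as a function of $w$, equal to zero in the hole, and let $s$ be its oscillation on $r\le|w-c|\le2r$. Then $|\int_\gamma *dp|\lesssim s$ for every simple chain $\gamma$ over $\overline{D(c,r)}$.
\end{lemma}
\begin{proof}
The function $|p|$ is subharmonic. Comparing its means on the circles of radii $3r/2$ and $2r$, we see that its Riesz measure has mass $O(s)$ on $D(c,3r/2)$. On that disc write $|p|$ as a harmonic function minus a Green potential. The harmonic function has gradient $O(s/r)$ on $D(c,r)$. Along a segment or arc in $D(c,r)$, the absolute normal derivative of the Green function has integral $O(1)$, uniformly in the pole. This is because its singular part contributes the total variation of an angle. So the absolute normal derivative of $p$ has integral $O(s)$ along any segment or arc on which $p\ne0$ almost everywhere. The general case follows from parallel curves and Fatou's lemma.
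\end{proof}

Let $E$ consist of the branch points, together with $0$ if $g$ is even, and with $0$ and $1/4$ if $g$ is odd. Then $E$ has an odd number of points, at most $n$, and $X^+$ is part of the curve $\tilde y^2=\prod_{e\in E}(w-e)$. Remove a closest pair $e_1,e_1'$ from $E$, then a closest remaining pair $e_2,e_2'$, and so on, until one point $e_0$ is left. For odd $g$ the points $0$ and $1/4$ form a pair. Put
\[
d_j=|e_j-e_j'|,\qquad D_j=|e_j-e_0|,\qquad R=\max\Bigl(1,\ \max_j\frac{D_j}{\log(2+D_j/d_j)}\Bigr).
\]

\begin{lemma}\label{lem:scale}
For $a\in\Hc^g(\lambda_1,\lambda_2)$ we have $K(a)\gtrsim R$.
\end{lemma}
\begin{proof}
We know that $K\ge1$. Fix $j$, and apply Lemma~\ref{lem:area}(a) to
\[
\Xi=\frac{dw}{\sqrt{(w-e_0)(w-e_j)(w-e_j')}}\prod_{i\ne j}\sqrt{\frac{w-e_i}{w-e_i'}} .
\]
Here we relabel each pair $i\neq j$ so that $e_i'$ is the member farther from $e_j$. The points present at the $i$-th step are $d_i$-separated. It follows that $e_i'$ has distance at least $d_i/4$ from $e_0$, $e_j$, $e_j'$ and all later pairs. For $i>j$, use $|e_i'-e_j|\geq d_i/2$ and $|e_i'-e_j'|\ge\max(d_j,d_i/2-d_j)$.

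Bound the $i$-th factor of $|\Xi|^2$ by $1+d_i/|w-e_i'|$, and remove these factors in increasing order of $i$. The $i$-th factor is at most $9$ outside $D(e_i',d_i/8)$. On this disc it has bounded mean, and the factors not yet removed are comparable to constants. So each removal changes the integral by a bounded factor. Since $|e_j'-e_0|\asymp D_j$, we obtain
\[
\|\Xi\|^2\lesssim\int_\C\frac{d^2w}{|w-e_0||w-e_j||w-e_j'|}\lesssim\frac{\log(2+D_j/d_j)}{D_j}.\qedhere
\]
\end{proof}

Replacing the coordinate $w$ by $c^2w$, and normalising $p_\omega$ in the new coordinate, multiplies all period vectors by $c$. We call this a \emph{rescaling}. For the torus under consideration we rescale from now on with $|c|^2=1/R$; the argument of $c$ is chosen later. Then the hole has radius $r_0\le1$, and $D_j\le\log(2+D_j/d_j)$. So there is a constant $C_0\geq1$ such that each pair with $D_j\ge C_0$ lies well inside $D(e_j,e^{-D_j/2})$. The hole lies well inside this disc too if $0$ belongs to the pair, because then $r_0\le4d_j$. The other points of $E$ lie in $D(e_0,2C_0)$. Put
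\[
z=\sqrt{w-e_0},\qquad h=\max\bigl(1,\max_{e\in E}|z(e)|\bigr).
\]

Let $\rho_0$ be a large constant. A \emph{gap} is a pair $(\rho,M)$ with $\rho\ge\rho_0$ and $\rho^2\le M\le\infty$, such that no point of $E$ has $\rho\le|z|<M$. By the pigeonhole principle, for every $Y$ larger than some constant $Y_0$ there is a gap
\begin{equation}\label{eq:gap}
\rho=Y^{(8n)^{-j}},\quad M=\rho^{8n}\le Y,\qquad\text{with }1\le j\le n+1 .
\end{equation}

Fix a gap. The points of $E$ with $|z|\ge M$ are \emph{far}, and they come in pairs. Start with the unit discs about the far $e_j$, and merge discs repeatedly. This encloses them in discs $D(c_i,r_i)$ with $1\le r_i\lesssim1$ such that the discs $D(c_i,10r_i)$ are disjoint. The parts of $X^+$ over the discs $D(c_i,3r_i)$ are the \emph{clusters}. The part over $|z|\le2\rho$ is the \emph{inner piece}. The rest is the \emph{outer region}, which the coordinate $z$ identifies with a plane domain. The hole is either \emph{inner} or lies in the disc of one cluster. When it is inner, $X'$ denotes the curve obtained by deleting the far branch points, and $g'$ is its genus.

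Put $z_i=\sqrt{c_i-e_0}$ and $h_i=|z_i|$. Let $\alpha_i$ be the boundary circle of the $i$-th cluster around $z_i$. Choose a vertex $v$ in the cluster, and a path from $v$ to $\alpha_i$ inside the cluster. Continue it radially outwards to $x_0$, making detours along the boundaries of other clusters. Together with its image under $\sigma$, this path gives a simple chain $\beta_i$ from $\sigma v$ to $v$, with $\int_{\beta_i}\Theta_\omega=2q_\omega(v)$. We set $t_i(\omega)=\frac1{2\pi i}\int_{\alpha_i}\Theta_\omega\in\R$.

\begin{lemma}\label{lem:periods}
Let $|\omega|=1$.
\begin{enumerate}
\item[(a)] We have $|t_i(\omega)|\lesssim1/h_i$. On the outer region $|\Theta_\omega|\lesssim|dz|$ and
\[
q_\omega=\omega z+\sum_it_i(\omega)\log\frac{z-z_i}{z+z_i}+O(1/|z|),
\]
with a single-valued remainder.
\item[(b)] Simple chains in the inner piece have $|U|\lesssim\rho$. If the hole is inner, their period vectors on $X^+$ and on $X'$ differ by $O(1/M)$.
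\item[(c)] Simple chains in the $i$-th cluster have $|U|\lesssim1/h_i$. Moreover $U(\alpha_i)$ is a positive multiple of $\sqrt{-1}\,(z_i+O(1))$, and in particular it is not zero.
\item[(d)] $U(\beta_i)=2z_i+O(1/h_i)$. If $t_j(1)=0$ for all $j$ with $h_j\ge h_i/2$, then $\Re z_i=O(1/h_i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\chi_0$ be a fixed cut-off which is $0$ on $D(e_0,4C_0)$ and $1$ outside $D(e_0,5C_0)$. For each pair with $D_j\ge C_0$, let $\chi_j$ be the logarithmic cut-off about $e_j$ which rises from $0$ at radius $e^{-D_j/2}$ to $1$ at radius $e^{-D_j/4}$. Then $\|d\chi_j\|\lesssim D_j^{-1/2}$ in $L^2$. The product $\chi$ of all these cut-offs therefore has $\|z\,d\chi\|\lesssim1$, and $z$ is a coordinate on $X^+$ over its support.

The closed form $\psi=\Theta_\omega-d(\chi\omega z)$ is square integrable. Its real part is the differential of a function which vanishes on $\partial X^+$. So $\int\psi\wedge\bar\psi=0$, which says that $\|\psi^{1,0}\|=\|\psi^{0,1}\|=\|z\bar\partial\chi\|$. Hence
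\begin{equation}\label{eq:L2}
\|\Theta_\omega-\chi\omega\,dz\|\lesssim\|z\,d\chi\| .
\end{equation}
Thus the even holomorphic function $f=\Theta_\omega/dz-\omega$ has norm $O(1)$ in $L^2(\{\chi>0\},d^2z)$, and it is $O(z^{-2})$ at infinity. Apply the Cauchy--Pompeiu formula to $\chi f$. Wherever $\chi=1$ it gives
\[
f(z)=\int\frac{d\mu(\zeta)}{z-\zeta},\qquad d\mu=\frac1\pi f\,\frac{\partial\chi}{\partial\bar\zeta}\,d^2\zeta .
\]
The measure $\mu$ is odd. By Cauchy--Schwarz, the part of $\mu$ coming from $\chi_0$ has total variation $O(1)$, and the part coming from $\chi_j$ has total variation $O(D_j^{-1/2})$.

So the part $\mu_{\rm in}$ over the inner piece has $\int|\zeta|\,d|\mu_{\rm in}|\lesssim1$. For $|z|\geq2\rho$ it contributes to $q_\omega$ the term $F_{\rm in}=\int\log(1-\zeta/z)\,d\mu_{\rm in}=O(1/|z|)$. The part of $\mu$ inside $\alpha_i$ has mass $t_i(\omega)$ and total variation $O(1/h_i)$. It is supported within distance $O(1/h_i)$ of $z_i$, and its distance from the outer region is $\gtrsim1/h_i$. This gives $|f|\lesssim1$. Replacing that part by a point mass at $z_i$ changes $q_\omega$ by $O(h_i^{-2}|z-z_i|^{-1})$, which is $O(1/|z|)$ on the outer region. The same holds at $-z_i$.

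(b) For $2\rho\le|z|\le4\rho$ we have $p_\omega=\Re(\omega z+F_{\rm in}+F_{\rm far})$, where
\[
F_{\rm far}=\int\log(1-z/\zeta)\,d(\mu-\mu_{\rm in})=O(\rho/M^2).
\]
So $|p_\omega|\lesssim\rho$ there, and Lemma~\ref{lem:flux} gives the first claim.

Now let $p_\omega'$ be the corresponding function on $X'$, and let $s$ be the maximum of $|p_\omega-p'_\omega|$ on $|z|=4\rho$. By the maximum principle, $s$ also bounds the difference on $|z|\le4\rho$. The function $p_\omega-p_\omega'-\Re F_{\rm far}$ extends harmonically to $|z|\ge2\rho$ and vanishes at infinity. By the Schwarz lemma for harmonic functions, its maximum modulus on $|z|=4\rho$ is at most $\frac4\pi\arctan\frac12<0.6$ times that on $|z|=2\rho$. Hence $s\le0.6s+O(1/M)$. Apply Lemma~\ref{lem:flux} to $p_\omega-p'_\omega$.

(c) On $3r_i\le|w-c_i|\le6r_i$ we have $|\Theta_\omega|\lesssim|dw|/h_i$ by (a). So the first claim follows from Lemma~\ref{lem:flux}. Let $\phi$ be the harmonic function on the cluster which is $1$ on $\alpha_i$, $-1$ on $\sigma\alpha_i$ and $0$ on $\partial X^+$. Its outward normal derivative is positive on $\alpha_i$. By Green's formula and oddness,
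\begin{equation}\label{eq:green}
2\pi t_i(\omega)=\int_{\alpha_i}p_\omega\,\partial_n\phi\,ds .
\end{equation}
Thus $t_i(\omega)$ is a positive multiple of an average of $p_\omega$ over $\alpha_i$, with weights independent of $\omega$. By (a), $p_\omega=\Re(\omega z_i)+O(1)$ on $\alpha_i$. This proves the second claim.

(d) Along the outer part of $\beta_i$ we have $|z|\ge0.9h_i$. The $j$-th logarithm in (a) has bounded imaginary part there, and it is $O(h_j/h_i)$ if $h_j<h_i/2$. So $\Im q_\omega=\Im(\omega z_i)+O(1/h_i)$ where the path meets $\alpha_i$. The part inside the cluster adds $O(1/h_i)$, as in (c). Under the extra hypothesis, $p_1=\Re z_i+O(1/h_i)$ on $\alpha_i$. By \eqref{eq:green}, $p_1$ vanishes somewhere on $\alpha_i$.
\end{proof}

\begin{lemma}\label{lem:basis}
The space $V$ has a basis of simple chains consisting of $n_0$ chains in the inner piece and, for each cluster, the chains $\alpha_i$ and $\beta_i$ and possibly further chains in the cluster. If the hole is inner, then $n_0=g'+2$ and the inner chains form a basis for $X'$. Otherwise the cluster of the hole has at least one further chain.
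\end{lemma}
\begin{proof}
Consider a piece with $j$ branch points. Its odd homology relative to the vertices is spanned by simple chains. By the Euler characteristic, it has dimension $j+2$ if the piece contains the hole, and $j-1$ otherwise. Choose a basis for each piece, including the nonzero class $\alpha_i$ for each cluster. With the $\beta_i$ this makes $n$ chains.

Suppose that an odd closed form has zero integral over all of them. Then it has an odd primitive vanishing at the vertices on each piece. It also has an odd primitive on the outer region, because its integrals over the $\alpha_i$ vanish. These primitives agree on $|z|=2\rho$ by oddness. They agree on $\alpha_i$ because the integral over $\beta_i$ vanishes. So the form annihilates $V$, and the chains span $V$.
\end{proof}

We now pass to integers. The period vectors of a torus lie in the lattice $\{U\mid\Im(\omega U)\in\pi\Z\text{ for all }\omega\in\Lambda_a\}$, rescaled as above. This lattice is similar to the conjugate of $\Lambda_a$. Choose the argument of the rescaling so that it has a reduced basis $1/L_1$, $\tau^*/L_1$, where $\tau^*=\xi+iL_1/L_2$ and $|\xi|\le\frac12$. Then $L_1/L_2=\Im\tau(a)\geq\sqrt3/2$, and
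\begin{equation}\label{eq:kl}
U(\gamma)=\frac{k(\gamma)+\xi\,l(\gamma)}{L_1}+i\,\frac{l(\gamma)}{L_2},\qquad k(\gamma),l(\gamma)\in\Z .
\end{equation}
Put $A=L_1L_2$. Lemmata~\ref{lem:area} and \ref{lem:scale} give
\[
A=R\covol(\Lambda_a)/\pi^2\lesssim\Area(a).
\]

A \emph{code} of $a$ consists of its cell, a basis of $V$ made of simple chains, and the values of $k$ and $l$ on this basis. There are $O(1)$ possible cells and bases, and a code determines the plane $\varphi_a(\C)$. By \eqref{eq:plane}, it is enough to count codes.

Suppose that $h\le B$. Lemma~\ref{lem:periods}(b), for a gap with $\rho\asymp B$ and $M=\infty$, bounds the period vectors of a basis by $O(B)$. Before rescaling this bound is $O(B\sqrt K)$. So every torus outside $\Gc(CB^2)$ has $h>B$ or $L_1/L_2>B$, for a suitable constant $C$. To prove (II) it suffices to treat, for large $B$, the three ranges
\[
L_2>B\text{ with }\max(h,L_1/L_2)>B,\qquad 1/B\le L_2\le B,\qquad L_2<1/B .
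\]

We record two consequences of Lemma~\ref{lem:periods}. First, $1/L_1\le|U(\alpha_i)|\lesssim1/h_i$, so $h_i\lesssim L_1$. Second, let $C_1$ be a large constant and suppose that $h_i>C_1L_2$. Then the integer $l$ vanishes on the simple chains of every cluster with $h_j\ge h_i/2$, so $t_j(1)=0$ for these clusters. By part (d),
\begin{equation}\label{eq:large}
|l(\beta_i)|\asymp h_iL_2,\qquad|k(\beta_i)|\lesssim|l(\beta_i)|+L_1/h_i .
\end{equation}
Define $W(s)=1$ for $s\le C_1L_2$, and $W(s)=s/L_1+1/(sL_2)$ otherwise.

\begin{lemma}\label{lem:count}
Let $L_2\ge1/B$, and fix a gap and the dyadic ranges of $L_1$, $L_2$ and the $h_i$. The numbers of possible values of $(k,l)$ on the basis of Lemma~\ref{lem:basis} obey the following bounds. The constants may depend on $B$ when $L_2<1$.
\begin{enumerate}
\item[(a)] The inner chains together have $O(\rho^{2n}A^{n_0})$ values. Each pair $(\alpha_i,\beta_i)$ has $O(W(h_i)A^2)$ values. Each further chain in the $i$-th cluster has $O(A/h_i)$ values.
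\item[(b)] Suppose that the hole is inner, and that $\tau^*$ is confined to a hyperbolic disc of radius $\delta$, where $\max(1/M,1/L_2)\le\delta\le1$. Then the inner chains have $O(\rho^{2n}\delta^2A^{n_0})$ values, and each pair $(\alpha_i,\beta_i)$ has $O(\delta A^2L_1/L_2)$ values.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By \eqref{eq:kl}, a vector with $|U|\lesssim s$ has $O((1+sL_1)(1+sL_2))$ values. Together with $h_i\lesssim L_1$, this gives all the claims except the one for pairs with $h_i>C_1L_2$. For those, $l(\alpha_i)=0$, and \eqref{eq:large} leaves $O\bigl((L_1/h_i)(h_iL_2)(h_iL_2+L_1/h_i)\bigr)$ values.

(b) Replace $\tau^*$ by the centre of the disc and $L_1$ by its dyadic value, which gives a fixed reference lattice. Up to a bounded common scale factor, this moves each vector $U$ by $O(\delta|U|)$.

Let $S\subset\C^{n_0}$ be the set of tuples of period vectors of all bases of simple chains, on all rescalings of all curves of genus $g'$. It is a definable cone of dimension at most $2g'+2=2n_0-2$. By Lemma~\ref{lem:periods}(b), the inner tuple has norm $O(\rho)$ and lies within $O(\delta\rho)$ of $S$. It therefore lies in one of $O(\delta^{2-2n_0})$ balls of radius $O(\delta\rho)$. Since $\delta\rho\ge1/L_2$, each ball contains $O((\delta^2\rho^2A)^{n_0})$ lattice points.

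The vector $U(\alpha_i)$ is not zero and has $O(L_1^2/h_i^2)$ values. Given its value, parts (c) and (d) of Lemma~\ref{lem:periods} confine $U(\beta_i)$ to a rectangle orthogonal to it, with sides $O(h_i)$ and $O(\delta h_i)$. Here we use $\delta h_i\gtrsim1$. The rectangle contains $O(\delta h_i^2A)$ lattice points.
\end{proof}

\begin{lemma}\label{lem:thick}
There is $c>0$ such that, for large $B$, the tori in $\Hc_T$ with $L_2>B$ and $\max(h,L_1/L_2)>B$ have $O(B^{-c}T^n)$ codes.
\end{lemma}
\begin{proof}
The letter $c$ denotes small positive constants. Fix the dyadic ranges of $L_1$, $L_2$ and $h$, and put $s=L_2/L_1$. The range of $\tau^*$ is covered by $O(\delta^{-2}(\delta+s))$ hyperbolic discs of radius $\delta$. We give two bounds for the number of codes.

First take a gap with $\rho\asymp h$ and $M=\infty$, and take $\delta=1/L_2$. Lemma~\ref{lem:count}(b) gives the bound
\begin{equation}\label{eq:first}
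O\bigl(h^{2n}(1/L_2+s)A^n\bigr).
\end{equation}

Next let $Y$ be the lower end of the dyadic range of $\min(h,L_2)$, and suppose that $Y>Y_0$. Take a gap \eqref{eq:gap}, and put $\delta=1/M$, so that $\rho^{2n}=\delta^{-1/4}$. There is at least one cluster, and we may assume that $h_1\asymp h$. Fix the dyadic ranges of the $h_i$ and write $W_i=W(h_i)\lesssim1$. If the hole is inner, Lemma~\ref{lem:count} bounds the number of codes by a constant times
\[
\rho^{2n}(\delta+s)\min(W_1,\delta/s)\,A^n\prod_{i>1}W_i\ \lesssim\ \delta^{1/4}A^n\prod_{i}\sqrt{W_i}.
\]
Here we used $\min(sW_1,\delta)\le\sqrt{s\delta W_1}$. If the hole lies in a cluster, then its further chain saves a factor $1/h_i\lesssim\delta$ in Lemma~\ref{lem:count}(a), and the same bound holds.

The sum of $\sqrt{W}$ over dyadic values between $C_1L_2$ and $O(L_1)$ is $O(1)$. So summing over each $h_i$ with $i>1$ costs a factor $O(\log Y)$. Since $\delta\le Y^{-c}$, the number of codes is
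\begin{equation}\label{eq:second}
O\bigl(\min(h,L_2)^{-c}\sqrt{W(h)}\,A^n\bigr).
\end{equation}
For bounded $h$ this follows from \eqref{eq:first}.

Now fix the dyadic range of $A$. The sum of \eqref{eq:second} over $h>C_1L_2$ and $L_2>B$ is $O(B^{-c}A^n)$. For $h\le C_1L_2$, a weighted geometric mean of \eqref{eq:first} and \eqref{eq:second} is $O(h^{-c}(1/L_2+s)^cA^n)$. As $s=L_2^2/A$, its sum over $L_2>B$ and $\max(h,1/s)>B$ is also $O(B^{-c}A^n)$. Finally, sum over dyadic $A\lesssim T$.
\end{proof}

When $L_2$ is bounded, the integers $l$ are too sparse for the covering argument, and we must fix them. The next lemma uses the standard Whitham calculus for a single differential; compare \cite{GS,CS}.

\begin{lemma}\label{lem:slice}
In a cell of $\Hc^{g'}$, the set of pairs $(a,\omega)$ with $\omega\ne0$ and a prescribed value of $\varphi_a(\omega)$ has dimension at most $g'$.
\end{lemma}
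\begin{proof}
Write $\Theta_\omega=b\,d\lambda/(\lambda y)$. Decompose the set into $C^1$ submanifolds on which the order of $b$ at each root of $a$ is constant. Take a tangent vector, and differentiate at fixed $\lambda$. The periods are constant, so $\dot q_\omega$ is a single-valued odd function. It is imaginary on $\partial X^+$ and has at most simple poles, located at the ramification points. By reflection, $\dot q_\omega=i\,Q(\lambda)/y$, where $Q$ is a polynomial of degree at most $g'+1$ with $\lambda^{g'+1}\overline{Q(\bar\lambda^{-1})}=Q(\lambda)$. The values of $q_\omega$ at the Sym points are constant, so $Q(\lambda_1)=Q(\lambda_2)=0$. Such polynomials form a real vector space of dimension $g'$.

If $Q=0$, then the derivative of $b^2/a$ vanishes. At each root of $a$ this function has constant odd order, hence nonzero order, so the root does not move. Thus $\dot a=0$ and $\dot\omega=0$.
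\end{proof}

Fix $g'$ and $r>0$, and put $n_0=g'+2$. Let $S_r\subset\C^{n_0}$ be the set of tuples of period vectors of bases of simple chains, on all rescaled curves of genus $g'$ whose hole and branch points lie in $|w|\le r$. For $l\in\R^{n_0}$ put
\[
Z(l)=\{x\in\R^{n_0}\mid x+il\in\overline{S_r}\}.
\]
The limiting argument below is close to those in \cite{CKKS,Og}.

\begin{lemma}\label{lem:null}
The set $S_r$ is bounded, and $\{sx\mid s>0,\ x\in Z(l)\}$ has Lebesgue measure zero.
\end{lemma}
\begin{proof}
The estimate \eqref{eq:L2} holds for a cut-off which is $0$ on $|w|\le2r$ and $1$ on $|w|\geq3r$, with $z=\sqrt w$. For $|\omega|=1$ it bounds the Dirichlet integral of $p_\omega$ over bounded regions, uniformly in the curve. By oddness and the maximum principle, it then bounds $p_\omega$ over bounded regions. So $S_r$ is bounded by Lemma~\ref{lem:flux}.

Consider a convergent sequence in $S_r$. We may assume that the cell and the basis are constant, and that the vertices and the radius of the hole converge.

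Suppose first that the hole shrinks to a point, or that two branch points collide outside the closure of the limiting hole. Then an unbounded number of disjoint annuli of fixed modulus surround the hole or the colliding points, and contain no branch point. On one of them the Dirichlet integral tends to zero, and hence so does the oscillation of $|p_\omega|$ on a fixed subannulus. By Lemma~\ref{lem:flux}, the period vectors of the simple chains inside it tend to zero. One such chain has a nonzero class: an arc between the Sym points, or a segment between a closest pair of the colliding branch points. So the limit satisfies a nontrivial rational linear relation. These limits contribute to $Z(l)$ only a subset of a countable union of linear hyperplanes.

Otherwise the limiting hole has positive radius, and each branch point either tends to its boundary or tends to a limit of its own outside. The latter limits define a rescaled curve $X''$ of genus $g''\le g'$. Since $|p_\omega|$ is subharmonic, it is at most a constant times $\log(|w|/r_0)$ near the hole. So by uniqueness, $p_\omega$ converges to the corresponding function of $X''$.

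Join $x_0$ to the limit of each of the $n_0$ vertices by a path which avoids the other limits. On the curves of the sequence, follow this path up to distance $\varepsilon$ from its end, and finish with a segment to the vertex. By Lemma~\ref{lem:flux}, the contribution of that segment is bounded by the supremum of $|p_\omega|$ on a disc of radius $O(\varepsilon)$. This is small, because $p_\omega$ vanishes at the limit point. So if $\varepsilon$ tends to zero slowly, the values of $q_\omega$ at the vertices converge to its values at the limit points on $X''$.

Any choice of paths to the vertices gives a basis of $V$, because changing the paths changes these values by an integer matrix congruent to the identity modulo $2$. Passing to a subsequence, we conclude that the limit in $\overline{S_r}$ is an invertible rational linear function of two kinds of data. These are the period vectors of a basis for $X''$, and the analogous vectors given by the values of $q_\omega$ at $g'-g''$ further points of its boundary.

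Now prescribe the imaginary part $l$. By Lemma~\ref{lem:slice}, with $\omega$ equal to the rescaling factor, the rescaled curve $X''$ is confined to a definable set of dimension at most $g''$. Each further boundary point is then confined to a finite set, since $\Theta_1$ has only finitely many zeros on the boundary. So these limits contribute to $Z(l)$ a subset of a countable union of definable sets of dimension at most $n_0-2$. The cones over such sets have measure zero.
\end{proof}

\begin{lemma}\label{lem:middle}
For fixed $B$, the tori in $\Hc_T$ with $1/B\le L_2\le B$ have $o(T^n)$ codes.
\end{lemma}
\begin{proof}
Here constants may depend on $B$. We have $L_1\asymp A\gtrsim1$ and $W(s)\lesssim1/s+s/A$. For a gap \eqref{eq:gap} of bounded size, Lemma~\ref{lem:count}(a) gives $O(A^n)$ codes in each dyadic range of $A$. It suffices to improve this to $o(A^n)$ as $A\to\infty$.

Fix a large number $Y$. Consider first the tori for which some point of $E$ has $Y\le|z|\le A/Y$. With the same bounded gap, one $h_i$ lies in this range up to a constant factor. Summing Lemma~\ref{lem:count}(a) over the dyadic $h_i$ gives $O(A^n/Y)$ codes.

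For the other tori, and for large $A$, we may use the gap $\rho=Y$, $M\asymp A/Y$. After summing over the $h_i$, the chains belonging to the clusters have $O(A^{n-n_0})$ values. If the hole lies in a cluster, its further chain saves a factor $O(Y/A)$, so these tori have $o(A^n)$ codes.

Suppose then that the hole is inner. The vector $l$ of the inner chains has boundedly many values, with a bound depending on $Y$. By Lemma~\ref{lem:periods}(b) and \eqref{eq:kl}, the inner tuple
\[
L_2U=(L_2^2/A)(k+\xi l)+il
\]
lies within $o(1)$ of $S_r$, where $r$ depends only on $B$ and $Y$. As $\overline{S_r}$ is compact, $k/A$ lies within $o(1)$ of $\{sx\mid B^{-2}\le s\le B^2,\ x\in Z(l)\}$. By Lemma~\ref{lem:null} this is a compact null set, and so is the union of its multiples by factors in $[1,2]$. Hence $k$ has $o(A^{n_0})$ values.

Altogether there are $O(A^n/Y)+o(A^n)$ codes, and $Y$ is arbitrary.
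\end{proof}

\begin{lemma}\label{lem:thin}
For large $B$, the tori in $\Hc_T$ with $L_2<1/B$ have $O(T^n/B+T^{n-1})$ codes, for $T\geq1$.
\end{lemma}
\begin{proof}
Take a gap \eqref{eq:gap} of bounded size, independent of $B$. By Lemma~\ref{lem:periods}, the integer $l$ vanishes on all simple chains in the inner piece and in the clusters. Hence $\Theta_1$ has an odd primitive on the inner piece which vanishes at its vertices. Also all $t_i(1)$ vanish, so $q_1=z+O(1/|z|)$ on the outer region. Thus $q_1^2$ has winding number one along the $w$-circle $|z|=2\rho$. By Lemma~\ref{lem:zeros}, the hole is not inner and the inner piece has only one branch point. So $n_0=0$.

Let the $i$-th cluster be that of the hole. Choose a large but bounded radius $r$ such that the annulus $r\le|w-c_i|\le2r$ lies in the outer region. By Lemmata~\ref{lem:flux} and \ref{lem:periods}(a), simple chains over $D(c_i,r)$ have $|U|\lesssim r/h_i$, and so they have $l=0$. Thus $\Theta_1$ has an odd primitive $q$ over this disc which vanishes at all its vertices. By Lemma~\ref{lem:periods}(d), on the boundary circle around $z_i$ we have $q=z-z_i+O(1/h_i)$, with a constant independent of $r$. On this circle $|z-z_i|\asymp r/h_i$, so $q^2$ has winding number two. By Lemma~\ref{lem:zeros}, the disc contains no branch point.

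The cluster therefore has exactly one further chain. We take it to be a lift $\gamma$ of the arc of angle $2\theta$ between the Sym points, on the same sheet as $\alpha_i$. On each sheet over $r_0\le|w|\le1$, the function $p_\omega$ with $|\omega|=1$ is harmonic, is $O(h_i)$, and vanishes on $|w|=r_0$. Its Fourier expansion shows that its flux through $|w|=r_0$ is uniformly distributed, up to an error $O(r_0h_i)$. Since $r_0\le e^{-h_i^2/3}$, we obtain
\[
k(\gamma)=\frac\theta\pi\,k(\alpha_i)+O(L_1/h_i^2).
\]
By \eqref{eq:large} we have $h_iL_2\gtrsim1$, so the error is $O(AL_2)=O(T/B)$. Given $k(\alpha_i)$, there are thus $O(1+T/B)$ values of $k(\gamma)$.

Now consider any cluster $j$, and put $\ell=|l(\beta_j)|\asymp h_jL_2$. Then $\ell\ge1$ and $1\lesssim L_1/h_j\lesssim T/\ell$. Each further chain has $O(T)$ values. By \eqref{eq:large}, the number of values of the pair $(\alpha_j,\beta_j)$ is at most a constant times
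\[
\sum_{1\le \ell\lesssim T}\frac T\ell\Bigl(\ell+\frac T\ell\Bigr)\lesssim T^2 .
\]
Multiplying these bounds gives $O(T^{n-1}(1+T/B))$ codes.
\end{proof}

Together with \eqref{eq:plane}, Lemmata~\ref{lem:thick}, \ref{lem:middle} and \ref{lem:thin} show that $N_{CB^2}(T)$ is finite for large $B$, and that
\[
\limsup_{T\to\infty}T^{-n}N_{CB^2}(T)\lesssim B^{-c}.
\]
This is statement (II), and the proof of Theorem~\ref{thm:main} is complete.

\begin{thebibliography}{CKKS}
\bibitem[Bo]{Bo} A.~I. Bobenko, \emph{Constant mean curvature surfaces and integrable equations}, Russian Math. Surveys \textbf{46} (1991), no.~4, 1--45.
\bibitem[Ca]{Ca} E. Carberry, \emph{Minimal tori in $S^3$}, Pacific J. Math. \textbf{233} (2007), 41--69.
\bibitem[CKKS]{CKKS} E. Carberry, M. Kilian, S. Klein and M.~U. Schmidt, \emph{The space of genus two spectral curves of constant mean curvature tori in $\R^3$}, arXiv:2110.00436.
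\bibitem[CS1]{CS} E. Carberry and M.~U. Schmidt, \emph{The closure of spectral data for constant mean curvature tori in $S^3$}, J. Reine Angew. Math. \textbf{721} (2016), 149--166. We follow the numbering of arXiv:1202.4517.
\bibitem[CS2]{CS2} E. Carberry and M.~U. Schmidt, \emph{The prevalence of tori amongst constant mean curvature planes in $\R^3$}, J. Geom. Phys. \textbf{106} (2016), 352--366.
\bibitem[CLR]{CLR} G. Comte, J.-M. Lion and J.-P. Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. \textbf{44} (2000), 884--888.
\bibitem[Dr]{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.
\bibitem[DM]{DM} L. van den Dries and C. Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. \textbf{85} (1994), 19--56.
\bibitem[EKT]{EKT} N.~M. Ercolani, H. Kn\"orrer and E. Trubowitz, \emph{Hyperelliptic curves that generate constant mean curvature tori in $\R^3$}, in Integrable systems (Luminy, 1991), Progr. Math. \textbf{115}, Birkh\"auser, 1993, 81--114.
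\bibitem[EO]{EO} A. Eskin and A. Okounkov, \emph{Asymptotics of numbers of branched coverings of a torus and volumes of moduli spaces of holomorphic differentials}, Invent. Math. \textbf{145} (2001), 59--103.
\bibitem[GS]{GS} P.~G. Grinevich and M.~U. Schmidt, \emph{Period preserving nonisospectral flows and the moduli space of periodic solutions of soliton equations}, Physica D \textbf{87} (1995), 73--98.
\bibitem[HOS]{HOS} N. Hasse, R. Ogilvie and M.~U. Schmidt, \emph{A new invariant for doubly periodic solutions of the sinh-Gordon equation}, arXiv:2610.39935.
\bibitem[Hi]{Hi} N.~J. Hitchin, \emph{Harmonic maps from a 2-torus to the 3-sphere}, J. Differential Geom. \textbf{31} (1990), 627--710.
\bibitem[HK]{HK} T. Horesh and Y. Karasik, \emph{Equidistribution of primitive lattices in $\R^n$}, arXiv:2012.04508.
\bibitem[Ja]{Ja} C. Jaggy, \emph{On the classification of constant mean curvature tori in $\R^3$}, Comment. Math. Helv. \textbf{69} (1994), 640--658.
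\bibitem[KSS]{KSS} M. Kilian, M.~U. Schmidt and N. Schmitt, \emph{Flows of constant mean curvature tori in the 3-sphere: the equivariant case}, J. Reine Angew. Math. \textbf{707} (2015), 45--86.
\bibitem[Og]{Og} R. Ogilvie, \emph{Whitham deformations of nodal spectral curves of the sinh-Gordon equation}, arXiv:2610.40197.
\bibitem[PS]{PS} U. Pinkall and I. Sterling, \emph{On the classification of constant mean curvature tori}, Ann. of Math. \textbf{130} (1989), 407--451.
\bibitem[Sch]{Sch} W.~M. Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. \textbf{35} (1968), 327--339.
\bibitem[YC]{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. \textbf{1834}, Springer, 2004.
\end{thebibliography}

\end{document}
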